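\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\p{\partial}
\def\Src{\mathcal S}
\def\Rec{\mathcal R}
\def\PP{\mathcal P}
\def\ZZ{\mathcal Z}
\def\NN{\mathcal N}
\def\CC{\mathcal C}
\def\WW{\mathcal W}
\def\inter{\mathrm{int}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diver}{div}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Global uniqueness with data on disjoint sets]{Global uniqueness for a hyperbolic inverse problem with data on disjoint sets, without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a compact Riemannian manifold with boundary, of dimension at least two. We study the operator $\p_t^2-\Delta_g+A+q$, with a complex vector field $A$ and a complex potential $q$, when the Dirichlet sources lie in one open set $\Src\subset\p M$ and the Neumann traces are recorded on another, possibly disjoint, open set $\Rec$. We prove that if one of the two sets satisfies the geometric control condition, then measurements on a finite time interval determine $(M,g)$ up to isometry, and $A$ and $q$ on the whole of $M$ up to gauge. The other set is arbitrary and no convexity is assumed. Previously $A$ and $q$ had been recovered from such data only for a known metric, near a strictly convex part of the boundary or along a convex foliation. The proof shows that the operator taking the waves of one system to those of another is triangular and, in almost every direction, pseudodifferential with an even symbol. Together these properties force it to be local.
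\end{abstract}

\maketitle

\section{Introduction}

Consider a compact, connected, smooth Riemannian manifold $(M,g)$ of dimension $n\ge2$ with $\p M\neq\emptyset$, a smooth complex vector field $A$ and a smooth complex function $q$. We put $L=-\Delta_g+A+q$ and write $u_f$ for the solution of
\begin{equation}\label{wave}
\begin{cases}
(\p_t^2+L)u=0 &\text{in }(0,\infty)\times M,\\
u=f &\text{on }(0,\infty)\times\p M,\\
u=\p_tu=0 &\text{at }t=0.
\end{cases}
\end{equation}
Sources in a nonempty open set $\Src\subset\p M$ and receivers in a nonempty open set $\Rec\subset\p M$ give, in time $T_*$, the response operator
\[
\Lambda^{T_*}_{\Src,\Rec}f=\big(\p_\nu u_f-\tfrac12(A,\nu)_gu_f\big)\big|_{(0,T_*)\times\Rec},
\qquad f\in C_0^\infty((0,T_*)\times\Src).
\]
Here $\nu$ is the outward unit normal and $(\cdot,\cdot)_g$ is bilinear. The inverse problem is to find $(M,g)$, $A$ and $q$ from this operator. We are interested in the case where $\Src$ and $\Rec$ are disjoint.

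There are two obvious obstructions. One is given by the isometries that fix $\Src\cup\Rec$. The other is the passage from $L$ to $\kappa L\kappa^{-1}$, where $\kappa\in C^\infty(M)$ has no zeros and equals one on $\Src\cup\Rec$. This gauge transformation replaces $(A,q)$ by
\begin{equation}\label{gauge}
A_\kappa=A+2\kappa^{-1}\grad_g\kappa,\qquad q_\kappa=q+\kappa(A-\Delta_g)\kappa^{-1}.
\end{equation}

Equation \eqref{wave} is \emph{exactly controllable} from $\Src$ in time $T_0$ if each element of $L^2(M)\times H^{-1}(M)$ equals $(u_f(T_0),\p_tu_f(T_0))$ for some $f\in L^2((0,T_0)\times\Src)$. Under this hypothesis, Kian, Kurylev, Lassas and Oksanen \cite{KKLO} proved that if $(M,g)$ is known and $\Rec$ is strictly convex, then the response operator determines the gauge class of $(A,q)$ near $\Rec$. They continued the result into the region swept out by a strictly convex foliation. We remove the convexity and the foliation, recover $A$ and $q$ everywhere, and recover the manifold at the same time.

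Our first theorem uses the control hypothesis in the geometric form of Bardos, Lebeau and Rauch \cite{BLR}. Generalized geodesics are understood in the sense of \cite{MS} and have unit speed. A boundary point $\gamma(t)$ of such a curve is \emph{non-diffractive} if there is no neighborhood of $t$ in which $\gamma$ is an ordinary geodesic. Transversal reflections are examples. We say that $(M,g)$ satisfies the \emph{geometric control condition} from $\Src$ in time $T_0$ if
\begin{itemize}
\item[(G1)] no geodesic has contact of infinite order with $\p M$;
\item[(G2)] every generalized geodesic $\gamma:(0,T_0)\to M$ has a non-diffractive point in $\Src$.
\end{itemize}
By \cite{BLR}, this implies exact controllability from $\Src$ in every time larger than $T_0$, for all $A$ and $q$. Under (G1) the condition is essentially necessary as well \cite{BLR,BG}. It is the characterization of exact controllability invoked in \cite{KKLO}.

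To compare two systems $(M_j,g_j,A_j,q_j)$, $j=1,2$, we identify a neighborhood of $\overline{\Src\cup\Rec}$ in $\p M_1$ with an open subset of $\p M_2$ by a diffeomorphism. It need not be an isometry. Objects attached to the $j$th system carry the index $j$, and $d_j$ is the distance on $M_j$.

\begin{theorem}\label{th_main}
Let $n\ge2$ and let $\Src$ and $\Rec$ be open and nonempty. Suppose that $(M_1,g_1)$ and $(M_2,g_2)$ satisfy the geometric control condition from $\Src$ in time $T_0$, and that
\begin{equation}\label{data}
\Lambda^{T_*}_{1,\Src,\Rec}=\Lambda^{T_*}_{2,\Src,\Rec}
\quad\text{for some}\quad
T_*>\frac{T_0}2+\max_{j=1,2}\,\max_{x\in M_j}d_j(x,\Rec).
\end{equation}
Then there are an isometry $\Phi:M_1\to M_2$ that is the identity on $\Src\cup\Rec$, and a nowhere vanishing $\kappa\in C^\infty(M_1)$ with $\kappa=1$ on $\Src\cup\Rec$, such that
\begin{equation}\label{conclusion}
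\Phi^*A_2=(A_1)_\kappa,\qquad \Phi^*q_2=(q_1)_\kappa\qquad\text{on all of }M_1.
\end{equation}
The same holds if the geometric control condition is assumed from $\Rec$ instead, and $d_j(x,\Rec)$ is replaced by $d_j(x,\Src)$ in \eqref{data}.
\end{theorem}

For a known metric we can also work with the abstract control hypothesis of \cite{KKLO}, allowing contacts of infinite order.

\begin{theorem}\label{th_exact}
Let $n\ge2$ and $(M_1,g_1)=(M_2,g_2)=(M,g)$. Suppose that the first system is exactly controllable from $\Src$ in time $T_0$ and that \eqref{data} holds. Suppose also that $n=2$, or that $A_1=A_2$, or that the second fundamental form of $\p M$ is nonnegative. Then \eqref{conclusion} holds with $\Phi$ the identity and with $\kappa$ as in Theorem \ref{th_main}.
\end{theorem}

We do not know if the three alternatives in Theorem \ref{th_exact} can be dropped. Note also that the local theorem of \cite{KKLO} uses the time $2T_0$, whereas the time in \eqref{data} grows with the distance to $\Rec$. This is unavoidable in a global result, since points with $d(x,\Src)+d(x,\Rec)>T_*$ have no influence on the data.

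\begin{example}
Let $M$ be the Euclidean disc, $\Rec$ an open arc longer than half of the circle, and $\Src$ any open arc. In \cite[Example 1]{KKLO} the coefficients are recovered in the convex hull of $\Rec$. Theorem \ref{th_main} recovers them in the whole disc.
\end{example}

\begin{example}
Remove from the flat torus $\R^2/\mathbb Z^2$ finitely many open discs, with disjoint closures and diameters less than $1/4$, so that every straight segment of length $1/4$ meets one of them. Let $\Rec$ be an arc of one boundary circle and $\Src$ the union of the other circles. Consecutive transversal reflections are at most $1/4$ apart, and hence occur on different circles. Thus Theorem \ref{th_main} applies, although the boundary is strictly concave everywhere.
\end{example}

Section \ref{sec_counter} shows that the theorems fail for $n=1$. It also shows that they fail without the control hypothesis, even if $\Src$ and $\Rec$ are strictly convex, and even if almost every broken geodesic meets $\Src$.

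For $\Src=\Rec$ the problem is the subject of the Boundary Control method of Belishev \cite{Bel} and Belishev and Kurylev \cite{BK}, which rests on Tataru's unique continuation theorem \cite{Tat}; see \cite{KKL}. Non-self-adjoint operators were treated in that case, under the geometric control condition, by Kurylev and Lassas \cite{KL}. For disjoint sets and $A=0$, $q=0$, Lassas and Oksanen \cite{LO} determined $(M,g)$ under exact controllability or a weaker spectral bound. The analogue for interior sets on closed manifolds is due to Lassas, Nursultanov, Oksanen and Ylinen \cite{LNOY}. Ylinen \cite{Yl} recently found the sharp spectral threshold for that problem, together with counterexamples at the threshold. These results need less than geometric control, but they do not allow unknown lower order terms.

After \cite{KKLO}, the closest work on lower order terms is by Lassas, Liu, Saksala, Shedlock and Zhao \cite{LLSSZ}. They obtain a global result for symmetric perturbations on a known closed manifold, assuming geometric control and a symmetry condition on distance functions that takes the place of convexity. In the related problem of spectral data without norming constants, Feizmohammadi, Krupchyk and Uhlmann \cite{FKU} and Feizmohammadi and Krupchyk \cite{FK} supplement the control hypothesis by a condition on antipodal sets. Corollary \ref{cor_spec} below is a boundary result of that kind with no such condition. To our knowledge, Theorem \ref{th_main} is the first result for boundary sets with disjoint closures that recovers lower order terms under geometric control alone, and the first that recovers them together with the metric.

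Several of our ingredients have a history. Triangular operators relating two equations go back to the transformation operators of one-dimensional inverse spectral theory, and they enter the Boundary Control method in \cite{BP}. The correspondences between eigenspaces in \cite{FKU,FK,Yl} are spectral relatives of our operator $W$. That control operators are pseudodifferential along transversally reflected rays is known from the study of optimal controls \cite{DL,LN}. The parity that we use is the one inherited from differential operators, as in the odd class of \cite{KV}. The new step is to combine this parity with triangularity, as a substitute for convexity.

\subsection{Outline of the paper}

In Section \ref{sec_tools} we show that two systems with the same data have the same null controls. Consequently $u_{1,f}(T)\mapsto u_{2,f}(T)$ defines a bounded operator $W$. By approximate controllability it is triangular: it does not move supports farther from $\Src$. We also recall the facts about broken geodesics and geometric optics that are needed.

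Section \ref{sec_parity} contains the main argument. After rescaling at a point, a triangular operator becomes a convolution whose kernel is supported in a half-space. The operators built from $W$ have even symbols, because the covectors $\xi$ and $-\xi$ can be produced by sending waves of opposite frequencies along the same ray. An even kernel supported in a half-space is supported in a hyperplane, and this rigidity makes the symbol independent of $\xi$.

In Section \ref{sec_recovery} we apply the argument three times, to recover the manifold, then $A$, and then $q$. Section \ref{sec_compl} treats control from $\Rec$, Theorem \ref{th_exact}, spectral data and the counterexamples.

\section{Tools for the inverse problem}\label{sec_tools}

Throughout we fix a time $T$ such that
\[
T>T_0/2,\qquad r_*:=T_*-T>\max_{j=1,2}\,\max_{x\in M_j}d_j(x,\Rec).
\]

\subsection{Null controls}

For an open set $\Gamma\subset\p M$ let $M(\Gamma,r)=\{x\in M;\ d(x,\Gamma)<r\}$. For $X\subset M$ we regard $L^2(X)$ as the subspace of $L^2(M)$ of functions vanishing outside $X$. By \cite{LLT}, $f\mapsto u_f$ is continuous from $L^2((0,T)\times\p M)$ to $C([0,T];L^2(M))$. In particular, the control map
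\[
U:L^2((0,T)\times\Src)\to L^2(M),\qquad Uf=u_f(T),
\]
is bounded. We call the elements of $\ker U$ null controls. For $\psi\in L^2(M)$, let $y^\psi$ solve $(\p_t^2+L)y=0$ in $\R\times M$ with zero Dirichlet data, $y(0)=\psi$ and $\p_ty(0)=0$.

We use the following standard consequences of \cite{Tat} and finite speed of propagation; see \cite[Chapter 3]{KKL} and \cite[Lemma 2]{KKLO}.

\begin{lemma}\label{lem_tataru}
Let $\Gamma\subset\p M$ be open and nonempty.
\begin{itemize}
\item[(a)] For $0<r\le T$, the closure of $\{u_f(T);\ f\in C_0^\infty((T-r,T)\times\Gamma)\}$ in $L^2(M)$ is $L^2(M(\Gamma,r))$.
\item[(b)] If $r>0$ and $\p_\nu y^\psi=0$ on $(-r,r)\times\Gamma$, then $\psi=0$ in $M(\Gamma,r)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem_onto}
If \eqref{wave} is exactly controllable from $\Src$ in time $2T$, then $U$ is surjective.
\end{lemma}

\begin{proof}
Let $\psi\in L^2(M)$ and $y(t)=y^\psi(t-T)$. Choose $f\in L^2((0,2T)\times\Src)$ so that the Cauchy data of $u_f-y$ vanish at $t=2T$, and let $\check f(t)=f(2T-t)$. Reversing time gives $(u_f-y)(2T-t)=u_{\check f}(t)$. At $t=T$ this reads $\psi=u_f(T)-u_{\check f}(T)$.
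\end{proof}

The next lemma plays the role of Blagove\v{s}\v{c}enski\u{\i}'s identity. Define
\[
\NN_j:L^2(M_j)\to\mathcal D'((-r_*,r_*)\times\Rec),\qquad \NN_j\psi=\p_\nu y_j^\psi .
\]
This map is continuous, since averages of $y^\psi_j$ against test functions of $t$ depend continuously on $\psi$ in $H^2(M_j)$.

\begin{lemma}\label{lem_null}
If \eqref{data} holds, then $\NN_1U_1=\NN_2U_2$ and $\ker U_1=\ker U_2$.
\end{lemma}

\begin{proof}
Let $f\in C_0^\infty((0,T)\times\Src)$. Let $u_j$ be the solution with boundary value $f(t)-f(2T-t)$, extended by zero to $t<0$. The function
\[
y_j(t)=\tfrac12\big(u_j(T+t)+u_j(T-t)\big)
\]
is even, vanishes on the boundary and equals $U_jf$ at $t=0$. Thus $y_j=y_j^{U_jf}$. As $y_j$ vanishes on the boundary, its normal derivative on $\Rec$ is the average of the responses at the times $T\pm t$. For $|t|<r_*$ these times are smaller than $T_*$. Hence \eqref{data} and causality give $\NN_1U_1f=\NN_2U_2f$, and this extends to $f\in L^2$ by continuity. Finally, each $\NN_j$ is injective by Lemma \ref{lem_tataru}(b).
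\end{proof}

Suppose from now on that
\begin{equation}\label{null}
U_1\text{ is surjective}\quad\text{and}\quad\ker U_1=\ker U_2 .
\end{equation}
Then $U_1$ has a bounded right inverse $U_1^\dagger$, and $W=U_2U_1^\dagger$ is the unique operator that satisfies
\[
W:L^2(M_1)\to L^2(M_2),\qquad WU_1=U_2 .
\]

\begin{lemma}\label{lem_W}
For open $\Gamma\subset\Src$ and $0<r\le T$,
\begin{equation}\label{triang}
W\,L^2(M_1(\Gamma,r))\subset L^2(M_2(\Gamma,r)).
\end{equation}
If $U_2$ is surjective too, then $W$ is invertible, equality holds in \eqref{triang}, and $g_1$ and $g_2$ induce the same metric on $\Src$.
\end{lemma}

\begin{proof}
The inclusion follows from Lemma \ref{lem_tataru}(a) and the boundedness of $W$. If $U_2$ is surjective, exchanging the two systems gives $W^{-1}$ and the reverse inclusion. Then $L^2(M_j(\Gamma,r))\cap L^2(M_j(\Gamma',r))$ is trivial for $j=1$ if and only if it is trivial for $j=2$. Triviality means that $d_j(\Gamma,\Gamma')\ge2r$. Shrinking $\Gamma,\Gamma'\subset\Src$ to points, we get $d_1(z,z')=d_2(z,z')$ for nearby $z,z'\in\Src$. Therefore the induced metrics agree.
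\end{proof}

\subsection{Broken geodesics}

In the rest of this section the two metrics on $\Src$ are assumed to agree. We identify vectors and covectors by means of the metric. A broken geodesic on a compact interval is \emph{regular} if it meets the boundary finitely many times, always transversally. Almost every unit vector, and almost every inward unit vector at the boundary, generates a broken geodesic that is regular on all compact intervals; see \cite[Section 1.3]{SV}.

Let
\[
\ZZ=\{p=(s,z,\zeta);\ 0\le s\le T,\ z\in\Src,\ \zeta\in T_z\Src,\ |\zeta|\le1\}.
\]
For $|\zeta|<1$, let $\gamma_{j,p}$ be the broken geodesic of $M_j$ that leaves $z$ with velocity $\zeta-\sqrt{1-|\zeta|^2}\,\nu$, and write
\[
x_j(p)=\gamma_{j,p}(s),\qquad\Psi_j(p)=\dot\gamma_{j,p}(s).
\]
Let $\PP_j$ consist of those $p$ with $0<s<T$ and $|\zeta|<1$ for which $\gamma_{j,p}$ is regular on $[0,s]$ and $x_j(p)\in M_j^\inter$. This set is open and has full measure in $\ZZ$, and $\Psi_j$ is a local diffeomorphism from $\PP_j$ to the unit sphere bundle of $M_j^\inter$. We put $\PP=\PP_1\cap\PP_2$ and
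\[
\Omega=\{\lambda\Psi_1(p);\ p\in\PP,\ \lambda\in\R\setminus0\}\subset T^*M_1^\inter\setminus0.
\]
The cone $\Omega$ is open and symmetric. Its fiber over $x$ is denoted by $\Omega_x$.

Under (G1), a generalized geodesic is determined by its initial data, and the resulting flow is continuous on the unit sphere bundle with each boundary vector identified with its reflection \cite{MS}, \cite[Section 24.3]{H}. In that case $\gamma_{j,p}$ and $x_j(p)$ are defined for all $p\in\ZZ$ and depend continuously on $p$. If also (G2) holds, apply it on $(-T_0/2,T_0/2)$ to see that
\begin{equation}\label{cover}
\begin{gathered}
\text{every unit vector over $M_j^\inter$ equals $\pm\dot\gamma_{j,p}(s)$}\\
\text{for some $p=(s,z,\zeta)\in\ZZ$ with $0<s<T$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem_cont}
Suppose that $(M_1,g_1)$ satisfies the geometric control condition. Then $\Omega$ has full measure in $T^*M_1$. Moreover, if $H\in C(\ZZ)$ and $a:\Omega\to\C$ satisfy
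\begin{equation}\label{aH}
a(\lambda\Psi_1(p))=H(p),\qquad p\in\PP,\ \lambda\ne0,
\end{equation}
then $a$ extends continuously to $T^*M_1^\inter\setminus0$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be the set of interior unit vectors $v$ whose broken geodesic is regular on $[-T,T]$ and for which $\pm v\notin\Psi_1(\PP_1\setminus\PP)$. It has full measure, since $\PP_1\setminus\PP$ is a null set and $\Psi_1$ is smooth on $\PP_1$. By (G2), $\Omega'\subset\Omega$.

Let $v$ be any interior unit vector, and let $\gamma$ be its generalized geodesic. After replacing $v$ by $-v$ if necessary, $\gamma$ has a non-diffractive point $z_0\in\Src$ at a time $-s_0\in(-T,0)$. Let $\zeta_0$ be its tangential velocity there, and $p_0=(s_0,z_0,\zeta_0)$.

Take $v_k\in\Omega'$ with $v_k\to v$. Their broken geodesics meet $\p M_1$ at times that converge to $-s_0$. Otherwise a subsequence would consist of ordinary geodesics on a fixed neighborhood of $-s_0$, and their limit $\gamma$ would be an ordinary geodesic there. By continuity of the flow, for large $k$ we have $v_k=\Psi_1(p_k)$ with $p_k\in\PP$ and $p_k\to p_0$. Thus $a(v_k)\to H(p_0)$.

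So $a|_{\Omega'}$ has a limit at every interior unit vector, and it therefore has a continuous extension. The extension agrees with $a$ at all unit vectors of $\Omega$, because $a$ is continuous on $\Omega$ by \eqref{aH}. Extend it homogeneously of degree zero.
\end{proof}

\subsection{Geometric optics}

All pseudodifferential and Fourier integral operators below are classical, with kernels compactly supported in the interior of the manifolds concerned. For $p=(s,z,\zeta)\in\PP$ and $\lambda\in\R\setminus0$, let
\[
\beta(p,\lambda)=(T-s,z;\,-\lambda,\lambda\zeta)\in T^*((0,T)\times\Src).
\]
A source with a singularity at $\beta(p,\lambda)$ emits a wave along $\gamma_{j,p}$, \emph{for either sign of $\lambda$}. At time $T$ this wave is singular at $\lambda\Psi_j(p)$. The map
\[
\CC_j:\beta(p,\lambda)\mapsto\lambda\Psi_j(p)
\]
is locally a homogeneous canonical transformation.

\begin{lemma}\label{lem_GO}
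Each $\beta(p_0,\lambda_0)$, $p_0\in\PP$, has a conic neighborhood $\WW$ with the following property. There are Fourier integral operators $F_j$ of order zero, associated with $\CC_j$ and elliptic on $\WW$, such that $(U_j-F_j)B$ has a smooth kernel for every pseudodifferential operator $B$ with microsupport in $\WW$.

If $(M_1,g_1)=(M_2,g_2)$, then the principal symbols at $\beta(p,\lambda)\in\WW$ satisfy
\begin{equation}\label{symA}
\sigma(F_2)=\exp\Big(\frac12\int_0^s(A_2-A_1,\dot\gamma_p)_g\,dt\Big)\,\sigma(F_1).
\end{equation}
If moreover $A_1=A_2$, then $F_2-F_1$ has order $-1$, and
\begin{equation}\label{symq}
\sigma(F_2-F_1)=\Big(\frac1{2i\lambda}\int_0^s(q_2-q_1)(\gamma_p)\,dt\Big)\,\sigma(F_1).
\end{equation}
\end{lemma}

\begin{proof}
The first statement is the standard parametrix for transversally reflected rays \cite{Cha,GM}. We recall its form in order to compare the symbols. Extend the manifold and the coefficients across the boundary. Let $B_0$ be microlocally the identity on $\WW$, with slightly larger microsupport, and let $N$ be the number of reflections of $\gamma_{j,p_0}$.

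Modulo a smooth kernel, the operator $f\mapsto u_{j,B_0f}$ on $[0,T]\times M_j$ is a sum $E_{j,0}+\dots+E_{j,N}$ of Fourier integral operators. The term $E_{j,k}$ is carried by the bicharacteristics over the $k$th segments of the rays, and it solves the wave equation there modulo smooth kernels. The boundary conditions are $E_{j,0}=B_0$ near the starting point and $E_{j,k}=-E_{j,k-1}$ near the $k$th reflection. The operator $F_j$ is the restriction of $E_{j,N}$ to $t=T$. The restrictions to the boundary and to $t=T$ are transversal to the bicharacteristics, and they act on principal symbols by isomorphisms that depend only on the metric.

Let the metrics agree. Along a bicharacteristic the time frequency is $-\lambda$, the spatial covector is $\lambda\dot\gamma_p$, and the Hamilton field of the principal symbol is $2\lambda\,d/dt$. By \cite[Theorem 25.2.4]{H}, the principal symbol $\sigma_j$ of $E_{j,k}$, viewed as a half-density, satisfies
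\[
\frac{2\lambda}{i}\,\mathcal L_{d/dt}\,\sigma_j+i\lambda(A_j,\dot\gamma_p)_g\,\sigma_j=0,
\]
where $\mathcal L$ is the Lie derivative. So the logarithmic derivative of $\sigma_2/\sigma_1$ is $\frac12(A_2-A_1,\dot\gamma_p)_g$. By the boundary conditions, this ratio starts from $1$ and is continuous at the reflections. This proves \eqref{symA}.

If $A_1=A_2$, then $E_{2,k}-E_{1,k}$ is one order lower than $E_{1,k}$. Write its principal symbol as $m\sigma_1$. Modulo smooth kernels,
\[
(\p_t^2+L_2)(E_{2,k}-E_{1,k})=-(q_2-q_1)E_{1,k}.
\]
The same theorem gives $\frac{2\lambda}{i}\,\frac{dm}{dt}=-(q_2-q_1)$. The function $m$ starts from $0$ and is continuous at the reflections, whence \eqref{symq}.
\end{proof}

\section{A parity argument}\label{sec_parity}

\subsection{Triangular operators with even symbols}

Let $Q$ be a bounded operator on $L^2(M_1)$. We call it \emph{triangular} if it maps $L^2(M_1(\Gamma,r))$ into itself for all open $\Gamma\subset\Src$ and $0<r\le T$. We write $\equiv$ for equality modulo compact operators between $L^2$ spaces.

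We say that $Q$ \emph{has the symbol $a$ near} $(x,\xi)\in T^*M_1^\inter\setminus0$ if there are pseudodifferential operators $B$ and $Q'$ of order zero such that
\[
QB\equiv Q',\qquad \sigma(B)=1\ \text{ and }\ \sigma(Q')=a\ \text{ near }(x,\xi).
\]
If this holds near every point of $\Omega$, we say that $Q$ has the symbol $a$ on $\Omega$. Our goal in this subsection is the following rigidity statement.

\begin{proposition}\label{prop_rigid}
Suppose that $(M_1,g_1)$ satisfies the geometric control condition. Let $Q$ be triangular, with a symbol $a$ on $\Omega$ that satisfies \eqref{aH} for some $H\in C(\ZZ)$. Then there is $b\in C(M_1^\inter)$ such that $H(p)=b(x_1(p))$ whenever $p\in\ZZ$ and $x_1(p)\in M_1^\inter$.
\end{proposition}

Two lemmas prepare the proof. Neither uses the geometric control condition. Given $x\in M_1^\inter$, choose coordinates $y$ centered at $x$, and a cutoff $\chi$ supported in the chart with $\chi=1$ near $x$. Put
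\[
D_h\psi(y)=h^{-n/2}\psi(y/h),\qquad Q_h=D_h^{-1}\chi Q\chi D_h .
\]
The operators $Q_h$ are bounded on $L^2(\R^n)$, uniformly in $h>0$. We write $a(x,D)$ for the Fourier multiplier with symbol $a(x,\cdot)$, the point $x$ being frozen.

\begin{lemma}\label{lem_blowup}
If $Q$ has the symbol $a$ near $(x,\xi)$, and $\hat\psi\in C_0^\infty(\R^n\setminus0)$ is supported in a small enough cone around $\xi$, then $Q_h\psi\to a(x,D)\psi$ in $L^2(\R^n)$ as $h\to0$. In particular, the symbol is uniquely determined by $Q$.
\end{lemma}

\begin{proof}
Conjugation by $D_h$ turns a full symbol $c(y,\eta)$ into $c(hy,\eta/h)$. Hence every pseudodifferential operator $P$ of order zero satisfies
\[
\norm{P\chi D_h\psi-\chi D_h\,\sigma(P)(x,D)\psi}_{L^2}\to0 .
\]
Apply this to $B$ and to $Q'$. As $\chi D_h\psi\to0$ weakly, compact operators map it to a sequence tending to zero in norm. Thus, with errors in $L^2$,
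\begin{align*}
Q\chi D_h\psi&=QB\chi D_h\psi+o(1)=Q'\chi D_h\psi+o(1)\\
&=\chi D_h\,a(x,D)\psi+o(1).\qedhere
\end{align*}
\end{proof}

Let $\Gamma\subset\Src$ be open and $\rho=d_1(\cdot,\Gamma)$. We call $x\in M_1^\inter$ \emph{generic for $\Gamma$} if $\rho(x)<T$, $\rho$ is differentiable at $x$, and $\Omega_x$ has full measure in $T_x^*M_1$. At such a point $|d\rho(x)|=1$. Note that $\Omega_x\ne\emptyset$ implies $d_1(x,\Src)<T$. So if $\Omega$ has full measure, almost every point is generic for $\Src$, by the theorems of Fubini and Rademacher.

\begin{lemma}\label{lem_key}
Let $Q$ be triangular, with a symbol $a$ on $\Omega$ that is even in $\xi$. Let $x$ be generic for $\Gamma$ and put $\theta=d\rho(x)$. Then
\begin{equation}\label{transl}
a(x,\xi+t\theta)=a(x,\xi)\qquad\text{whenever }\xi,\ \xi+t\theta\in\Omega_x .
\end{equation}
\end{lemma}

\begin{proof}
Choose the coordinates so that $\theta=dy^n$ at $x$. By Lemma \ref{lem_blowup} and a partition of unity, $Q_h\psi\to a(x,D)\psi$ whenever $\hat\psi\in C_0^\infty(\Omega_x)$. Such $\psi$ are dense in $L^2(\R^n)$ and the $Q_h$ are uniformly bounded. Therefore $a(x,\cdot)$ is bounded, and $Q_h\to a(x,D)$ strongly on $L^2(\R^n)$.

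Let $\psi,\psi'\in C_0^\infty(\R^n)$ be supported in $\{y^n<c\}$ and $\{y^n>c\}$, respectively. We have $\rho(hy)=\rho(x)+hy^n+o(h)$, uniformly for bounded $y$. So for small $h$ the function $D_h\psi$ is supported in $M_1(\Gamma,\rho(x)+hc)$, and $D_h\psi'$ is supported outside this set. Triangularity gives $(Q_h\psi,\psi')_{L^2}=0$. In the limit, $(a(x,D)\psi,\psi')_{L^2}=0$.

It follows that the convolution kernel $k$ of $a(x,D)$ vanishes in $\{y^n>0\}$. But $k$ is even, because $a(x,\cdot)$ is even. Hence $k$ is supported in the hyperplane $\{y^n=0\}$.

For $\phi\in C_0^\infty(\R^{n-1})$, the bounded function
\[
\xi_n\mapsto\int a(x,\xi',\xi_n)\phi(\xi')\,d\xi'
\]
now has its inverse Fourier transform supported at the origin. It is a bounded polynomial, that is, a constant. Thus $a(x,\cdot)$ agrees almost everywhere with a function of $\xi'$ alone. As it is continuous on the open set $\Omega_x$, we obtain \eqref{transl}.
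\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rigid}]
By \eqref{aH} the symbol $a$ is even. By Lemma \ref{lem_cont}, $\Omega$ has full measure and $a$ extends continuously to $T^*M_1^\inter\setminus0$. Let $x$ be generic for $\Src$. By continuity, \eqref{transl} holds for all $t$ and all $\xi$ that are not parallel to $\theta$. Letting $t\to\infty$ and using homogeneity, we get
\[
a(x,\xi)=a(x,\theta+\xi/t)\to a(x,\theta).
\]
So $a(x,\cdot)$ is constant for almost every $x$, and by continuity for every $x\in M_1^\inter$. Call this constant $b(x)$. Then $H=b\circ x_1$ on $\PP$, and the claim follows because $\PP$ is dense in $\ZZ$.
\end{proof}

\subsection{Three operators obtained from $W$}

\begin{proposition}\label{prop_three}
Assume \eqref{null}. Each of the following operators $Q$ is bounded on $L^2(M_1)$, is triangular, and has a symbol $a$ on $\Omega$ that satisfies \eqref{aH} with the stated function $H$ on $\PP$.
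\begin{itemize}
\item[(i)] If $U_2$ is surjective and $\varphi\in C^\infty(M_2)$, then
\[
Q=W^{-1}\varphi W,\qquad H(p)=\varphi(x_2(p)).
\]
\item[(ii)] If $(M_1,g_1)=(M_2,g_2)$, then
\[
Q=W,\qquad H(p)=\exp\Big(\frac12\int_0^s(A_2-A_1,\dot\gamma_p)_g\,dt\Big).
\]
\item[(iii)] If $(M_1,g_1)=(M_2,g_2)$, $A_1=A_2$, and $Y$ is a smooth vector field, then
\[
Q=Y(W-I),\qquad H(p)=\frac12(Y,\Psi(p))_g\int_0^s(q_2-q_1)(\gamma_p)\,dt .
\]
\end{itemize}
\end{proposition}

\begin{proof}
In case (iii), the difference $u_{2,f}-u_{1,f}$ has zero initial and boundary data, and
\[
(\p_t^2+L_2)(u_{2,f}-u_{1,f})=(q_1-q_2)u_{1,f}.
\]
By the energy estimate, $U_2-U_1$ is bounded into $H^1(M)$. Hence so is $W-I=(U_2-U_1)U_1^\dagger$, and $Q$ is bounded on $L^2(M)$. Boundedness is clear in the other cases. Triangularity follows from Lemma \ref{lem_W}, since $\varphi$ and $Y$ act locally.

Fix $p\in\PP$ and $\lambda\ne0$, and take $\WW$ and $F_j$ from Lemma \ref{lem_GO}. Let $B$ have order zero, principal symbol $1$ near $\lambda\Psi_1(p)$, and microsupport in a small cone around that point. By ellipticity there is a Fourier integral operator $E$ of order zero, associated with $\CC_1^{-1}$ and microlocalized to a closed subcone of $\WW$, such that $F_1E\equiv B$. The operators $(U_j-F_j)E$ have smooth kernels. Therefore $B\equiv U_1E$, and
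\[
WB\equiv WU_1E=U_2E\equiv F_2E .
\]
In case (ii), $F_2E$ is pseudodifferential and \eqref{symA} gives its symbol.

In case (i), Egorov's theorem gives a pseudodifferential operator $B_\varphi$ with microsupport in $\WW$ such that $\varphi F_2E\equiv F_2B_\varphi E$. On the subcone above, its principal symbol at $\beta(p',\lambda')$ is $\varphi(x_2(p'))$. Thus
\[
\varphi WB\equiv U_2B_\varphi E=WU_1B_\varphi E,
\qquad
W^{-1}\varphi WB\equiv F_1B_\varphi E .
\]
The last operator is pseudodifferential with the stated symbol.

In case (iii), the boundedness of $Q$ gives
\[
QB\equiv QU_1E=Y(U_2-U_1)E\equiv Y(F_2-F_1)E .
\]
The principal symbol of $Y$ at $\lambda\Psi(p)$ is $i\lambda(Y,\Psi(p))_g$. Multiplying this by the factor in \eqref{symq} gives $H(p)$.

A covector of $\Omega$ may have several representations $\lambda\Psi_1(p)$. They yield the same value by the uniqueness in Lemma \ref{lem_blowup}. So $a$ is well defined on $\Omega$.
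\end{proof}

\section{Recovery of the manifold and the lower order terms}\label{sec_recovery}

The set $\Rec$ plays no role until the very end of the proof. What we really show is that the null controls determine the system.

\begin{proposition}\label{prop_main}
Suppose that both manifolds satisfy the geometric control condition from $\Src$ in time $T_0<2T$, and that $\ker U_1=\ker U_2$. Then \eqref{conclusion} holds with an isometry $\Phi$ that is the identity on $\Src$ and a nowhere vanishing $\kappa\in C^\infty(M_1)$ that equals one on $\Src$.
\end{proposition}

By \cite{BLR} and Lemma \ref{lem_onto}, both control maps are surjective, so the results of Sections \ref{sec_tools} and \ref{sec_parity} apply. The proof occupies the next three subsections.

\subsection{The manifold}

Embed $M_2$ into a Euclidean space. Apply Propositions \ref{prop_three}(i) and \ref{prop_rigid} to the coordinate functions $\varphi$. This is allowed because $x_2$ is continuous on $\ZZ$. We obtain a continuous map $\Phi:M_1^\inter\to M_2$ such that
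\begin{equation}\label{Phi}
\Phi(x_1(p))=x_2(p)
\end{equation}
whenever $x_1(p)$ is an interior point.

By \eqref{cover}, every geodesic in $M_1^\inter$ is locally, up to orientation, of the form $s\mapsto x_1(s,z,\zeta)$. Its image is $s\mapsto x_2(s,z,\zeta)$, which has unit speed. Since $d_1$ on $M_1^\inter$ is the infimum of the lengths of piecewise geodesic interior paths, $\Phi$ does not increase distances. It therefore extends to $M_1$, and \eqref{Phi} holds on all of $\ZZ$ by continuity. Taking $s=0$ shows that $\Phi$ is the identity on $\Src$.

Exchanging the systems gives a map $\Phi':M_2\to M_1$ that does not increase distances and satisfies $\Phi'\circ x_2=x_1$. The maps $x_j$ have dense images, so $\Phi'=\Phi^{-1}$. Hence $\Phi$ is a bijection that preserves distances.

Such a map is a smooth isometry. Indeed, it is a homeomorphism and so preserves the boundary. The Myers--Steenrod theorem \cite{MyS} applies in the interior and also, as lengths of curves are preserved, on the boundary. In boundary normal coordinates $\Phi$ has the form $(r,z)\mapsto(r,\Phi(z))$, so it is smooth up to the boundary.

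Until the end of Section \ref{sec_q} we use $\Phi$ to identify the two manifolds with a single manifold $(M,g)$.

\subsection{The first order term}\label{sec_A}

Let $\alpha=\frac12(A_2-A_1,\cdot)_g$. The integral of a smooth one-form is continuous under uniform convergence of unit speed curves. So the function $H$ of Proposition \ref{prop_three}(ii) is continuous on $\ZZ$. Proposition \ref{prop_rigid} gives $\kappa\in C(M^\inter)$ with
\begin{equation}\label{kappa}
\kappa(x(p))=\exp\Big(\int_0^s\alpha(\dot\gamma_p)\,dt\Big)
\end{equation}
whenever $x(p)$ is an interior point. By \eqref{cover}, $\kappa$ has no zeros, and along every interior geodesic segment $c$ from $x$ to $x'$ we have
\begin{equation}\label{holonomy}
\kappa(x')=\kappa(x)\exp\Big(\int_c\alpha\Big).
\end{equation}
Reading \eqref{holonomy} in normal coordinates at $x$, we see that $\kappa$ is smooth and $d\kappa=\kappa\alpha$. Integrating this equation along the normal geodesics extends $\kappa$ to a smooth function on $M$ without zeros. Taking $\zeta=0$ and $s\to0$ in \eqref{kappa} gives $\kappa=1$ on $\Src$.

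Thus $A_2=A_1+2\kappa^{-1}\grad_g\kappa$, and the operator $\kappa^{-1}L_2\kappa$ has the same first order term as $L_1$. Its control map is $\kappa^{-1}U_2$, which has the same kernel as $U_2$.

\subsection{The potential}\label{sec_q}

It remains to apply the following lemma to $L_1$ and $\kappa^{-1}L_2\kappa$. This is the step where $n\ge2$ is essential.

\begin{lemma}\label{lem_q}
Suppose that $(M_1,g_1)=(M_2,g_2)$, that $A_1=A_2$, that \eqref{null} holds and that $\Omega$ has full measure. Then $q_1=q_2$.
\end{lemma}

\begin{proof}
Write $I(p)=\int_0^s(q_2-q_1)(\gamma_p)\,dt$. By Proposition \ref{prop_three}(iii), the symbol of $Y(W-I)$ is $\xi(Y)\,m(x,\xi)$, where
\[
m(\lambda\Psi(p))=\frac{I(p)}{2\lambda}.
\]
Since $Y$ is arbitrary, $m$ is a well defined continuous function on $\Omega$.

Let $x$ be generic for $\Src$, and let $\xi\in\Omega_x$ be not parallel to $\theta$. For small $t\ne0$, Lemma \ref{lem_key}, applied with all $Y$, gives the identity of covectors
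\[
m(x,\xi+t\theta)\,(\xi+t\theta)=m(x,\xi)\,\xi .
\]
The covectors $\xi$ and $\xi+t\theta$ are linearly independent, so $m(x,\xi)=0$. As $n\ge2$, such points $(x,\xi)$ are dense in $\Omega$. Hence $I=0$ on $\PP$. Differentiating in $s$, we find that $q_1=q_2$ on $x(\PP)$, which is dense in $M$.
\end{proof}

This completes the proof of Proposition \ref{prop_main}.

\subsection{The set $\Rec$}\label{sec_R}

\begin{proof}[Proof of Theorem \ref{th_main} with control from $\Src$]
By Lemma \ref{lem_null}, we can apply Proposition \ref{prop_main}. It remains to show that $\Phi$ is the identity on $\Rec$ and that $\kappa=1$ there.

We have $u_{2,f}\circ\Phi=\kappa u_{1,f}$, so $W\psi=(\kappa\psi)\circ\Phi^{-1}$. Also $\NN_2W=\NN_1$, by Lemma \ref{lem_null} and the surjectivity of $U_1$.

Let $\phi\in C^\infty(\p M_1)$. By solving the Cauchy problem in formal power series and using Borel's lemma, we find $\psi\in C^\infty(M_1)$ such that $\psi=0$ and $\p_\nu\psi=\phi$ on $\p M_1$, and $L_1\psi$ vanishes there to infinite order. All compatibility conditions hold, so $y_1^\psi$ is smooth. Evaluating $\NN_1\psi=\NN_2W\psi$ at $t=0$ gives
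\[
\phi(z)=\kappa(z')\phi(z'),\qquad z\in\Rec,\quad z'=\Phi^{-1}(z).
\]
Since $\phi$ is arbitrary, $z'=z$ and $\kappa(z)=1$.
\end{proof}

\section{Complementary results}\label{sec_compl}

Below, $\mu$ denotes a smooth positive function on $M_2$ such that the boundary measures satisfy $dS_1=\mu\,dS_2$ on $\Src\cup\Rec$.

\subsection{Control from $\Rec$}

Let $L_j'=-\Delta_{g_j}-A_j+q_j-\diver_{g_j}A_j$ be the transpose of $L_j$. Let $\Lambda_j'$ be its response operator with sources on $\Rec$ and receivers on $\Src$. Green's formula gives
\[
\int_0^{T_*}\!\!\int_\Rec(\Lambda^{T_*}_{j,\Src,\Rec}f)(t)\,\phi(T_*-t)\,dS_j\,dt
=\int_0^{T_*}\!\!\int_\Src f(T_*-t)\,(\Lambda_j'\phi)(t)\,dS_j\,dt .
\]
So the equality of the response operators implies $\Lambda_1'=\mu^{-1}\Lambda_2'\mu$. The right-hand side is the response operator of $\mu^{-1}L_2'\mu$.

Apply the part of Theorem \ref{th_main} already proved to $L_1'$ and $\mu^{-1}L_2'\mu$, with $\Src$ and $\Rec$ interchanged. We get an isometry that fixes $\Src\cup\Rec$, and therefore $\mu=1$ on this set. After identifying the manifolds we have $L_2'=(\mu\kappa)L_1'(\mu\kappa)^{-1}$. Transposing gives \eqref{conclusion} with the gauge $(\mu\kappa)^{-1}$. This finishes the proof of Theorem \ref{th_main}.

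\subsection{Exact controllability}

We turn to Theorem \ref{th_exact}. Fix $T'$ with $T_0/2<T'<T$. The next lemma replaces the first statement of Lemma \ref{lem_cont}. We use Hilbert--Schmidt norms because the boundary of $\Src$ may have positive measure.

\begin{lemma}\label{lem_ae}
Under the hypotheses of Theorem \ref{th_exact}, almost every covector has the form $\lambda\Psi(p)$ with $p=(s,z,\zeta)\in\PP$ and $s<T'$.
\end{lemma}

\begin{proof}
Let $V:L^2((0,T')\times\p M)\to L^2(M)$ be the map $f\mapsto u_{1,f}(T')$. By Lemma \ref{lem_onto} the operator $V1_\Src$ is surjective, so
\begin{equation}\label{obs}
\norm{\psi}\le C\norm{1_\Src V^*\psi},\qquad\psi\in L^2(M).
\end{equation}
Up to sign, $V^*\psi$ is the Neumann trace of the solution of the adjoint equation with zero Dirichlet data and Cauchy data $(0,\psi)$ at $t=T'$.

For almost every interior unit vector $v_0$, the broken geodesic through $v_0$ is regular on $[-T',T']$ and has interior end points. Fix such a $v_0$. For $(x,\xi)$ in a small cone around it, let $z_1(x,\xi),\dots,z_N(x,\xi)$ be the reflection points of the broken geodesic through $\xi/|\xi|$ in this time interval. We use the parametrix of Lemma \ref{lem_GO} for the adjoint equation. Microlocally in the cone, it shows that $V^*$ equals $G_1+\dots+G_N$ modulo a smooth kernel. Here $G_k$ is a Fourier integral operator of order zero, whose canonical transformation $\chi_k$ takes $(x,\xi)$ to a covector with spatial base point $z_k(x,\xi)$.

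Let $b\in C_0^\infty(T^*M^\inter\setminus0)$ be supported in the cone, and let $B_h=b(x,hD)$ be its semiclassical quantization. Apply \eqref{obs} to the images under $B_h$ of an orthonormal basis, and sum the squares. This gives
\[
\norm{B_h}_{HS}^2\le C\sum_k\norm{1_\Src G_kB_h}_{HS}^2+O(1).
\]
By Egorov's theorem, $G_kB_hB_h^*G_k^*$ is a semiclassical pseudodifferential operator whose principal symbol is bounded by $C|b|^2\circ\chi_k^{-1}$. Its kernel on the diagonal, multiplied by $(2\pi h)^n$, converges uniformly to the fiber integral of that symbol. The quantity $\norm{1_\Src G_kB_h}_{HS}^2$ is the integral of this diagonal over $(0,T')\times\Src$. Letting $h\to0$ and using that $\chi_k$ preserves volume, we get
\[
\int|b|^2\,dx\,d\xi\le C\int\sum_k1_\Src(z_k(x,\xi))\,|b|^2\,dx\,d\xi ,
\]
with $C$ independent of $b$. Hence for almost every $(x,\xi)$ in the cone, some $z_k(x,\xi)$ lies in $\Src$. Countably many such cones cover almost all covectors.
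\end{proof}

\begin{proof}[Proof of Theorem \ref{th_exact}]
Lemmas \ref{lem_onto} and \ref{lem_null} give \eqref{null}, and $\Omega$ has full measure by Lemma \ref{lem_ae}. If $A_1=A_2$, Lemma \ref{lem_q} finishes the proof. In the other two cases, let $w$ be the symbol of $W$ given by Proposition \ref{prop_three}(ii). We claim that $w(x,\cdot)$ is constant on $\Omega_x$ for almost every $x$.

Let $n=2$ and let $x$ be generic for $\Src$. By Lemma \ref{lem_key}, $w(x,\cdot)$ agrees almost everywhere with a function on the line $T_x^*M/\R\theta$. This function is even and homogeneous of degree zero, so it is constant.

Let the second fundamental form be nonnegative. Exhaust $\Src$ by a sequence of relatively compact open sets. Almost every $x$ is generic for one of them, say $\Gamma$. A geodesic coming from the interior cannot meet a convex boundary tangentially, and a shortest path cannot continue past a transversal intersection with the boundary. So a shortest path from $\overline\Gamma$ to $x$ is a regular geodesic of length less than $T$, and its final velocity is $\theta$. Thus $\theta\in\Omega_x$. Letting $t\to\infty$ in \eqref{transl} gives $w(x,\xi)=w(x,\theta)$, and the claim is proved.

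Since $w$ is continuous on the open set $\Omega$, it follows that $w(x,\xi)=\kappa(x)$ on $\Omega$. Here $\kappa$ is continuous on the open set $x(\PP)$ of full measure, and it satisfies \eqref{kappa} on $\PP$.

By Lemma \ref{lem_ae}, for almost every $x$ and almost every unit vector $v$ at $x$ we have $\pm v=\Psi(s,z,\zeta)$ with $s<T'$. The triple $(s+t,z,\zeta)$ remains in $\PP$ for $|t|<\min(T-T',d(x,\p M))$. So \eqref{holonomy} holds for $x'=\exp_x(tv)$ and these $t$. Consequently $\kappa$ agrees almost everywhere with a smooth function without zeros on a ball around $x$, whose radius is locally bounded from below. These balls cover $M^\inter$. Thus $\kappa$ extends smoothly to $M^\inter$, and \eqref{holonomy} holds for all short interior geodesics by continuity.

We now continue as in Section \ref{sec_A}, apply Lemma \ref{lem_q} to $L_1$ and $\kappa^{-1}L_2\kappa$, and obtain $\kappa=1$ on $\Rec$ as in Section \ref{sec_R}.
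\end{proof}

\subsection{Spectral data without norming constants}

\begin{corollary}\label{cor_spec}
Let $n\ge2$, let $A_1=A_2=0$ and let $q_1$, $q_2$ be real. Suppose that both manifolds satisfy the geometric control condition from $\Src$. Suppose that for every $\omega\in\R$ the space
\[
\{\p_\nu\phi|_\Src;\ L_j\phi=\omega\phi,\ \phi|_{\p M_j}=0\}
\]
is the same for $j=1$ and $j=2$. Then there is an isometry $\Phi:M_1\to M_2$ that fixes $\Src$ and satisfies $\Phi^*q_2=q_1$.
\end{corollary}

\begin{proof}
Take any $T>T_0/2$. For a real Dirichlet eigenfunction $\phi$ of $L_j$ with eigenvalue $\omega$,
\[
\int_{M_j}(U_jf)\,\phi\,dV_j=-\int_0^T\!\!\int_\Src\frac{\sin(\sqrt\omega\,(T-t))}{\sqrt\omega}\,f\,\p_\nu\phi\,dS_j\,dt,
\]
with the usual interpretation when $\omega\le0$. By completeness of the eigenfunctions, $U_1f=0$ if and only if $U_2(\mu f)=0$. So Proposition \ref{prop_main} applies to $L_1$ and $\mu^{-1}L_2\mu$. After identifying the manifolds, $L_2=(\mu\kappa)L_1(\mu\kappa)^{-1}$. As the first order terms vanish, $\mu\kappa$ is constant.
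\end{proof}

\subsection{Counterexamples}\label{sec_counter}

The following example is of the type used at a fixed frequency by Daud\'e, Kamran and Nicoleau \cite{DKN}. Let $(N,g_N)$ be a closed connected manifold, let $\varrho$ be smooth, even and positive, and put
\[
M=[-1,1]\times N,\quad g=dr^2+\varrho(r)^2g_N,\quad\Src=\{-1\}\times N,\quad\Rec=\{1\}\times N .
\]
Take $A_1=A_2=0$, $q_1=r$ and $q_2=-r$. These coefficients are not gauge equivalent on any open set. Nevertheless the response operators agree for all times.

To see this, expand in the eigenfunctions of $N$, take the Laplace transform in time with a large parameter $\sigma$, and multiply the solution by $\varrho^{(n-1)/2}$. Each mode then solves
\[
-y''+(v+q_j+\sigma^2)y=0
\]
with an even function $v(r)$. Let $y_\pm$ be the solutions with $y_\pm(\pm1)=0$ and $y_\pm'(\pm1)=\mp1$. On this mode the response operator is multiplication by $-1/y_+(-1)$. The Wronskian is constant, so $y_+(-1)=y_-(1)$. The reflection $r\mapsto-r$ interchanges these two numbers, and it also interchanges $q_1$ and $q_2$. Hence the two responses agree.

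If $N$ is a point, then $n=1$ and the geometric control condition holds, so the assumption $n\ge2$ is needed. Now let $\dim N\ge1$. If $\varrho=\cosh r$, then $\Src$ and $\Rec$ are strictly convex, so convexity cannot replace the control hypothesis, even for a local result. If $\varrho=1$, then the only rays that avoid $\Src$ are those lying in a slice $\{r\}\times N$. Thus it is not enough to require that almost every ray meet $\Src$.

\end{document}
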